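\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spn}{span}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\uR}{$\mathrm{R}_*$}

\begin{document}
\title{Embeddings of self-similar sets on the line\\ via elementary counting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Algom, Hochman and Wu (2024) proved the affine embeddings conjecture of Feng, Huang and Rao for strongly separated self-similar sets $X,Y\subseteq\mathbb{R}$ whose contraction ratios satisfy a Diophantine-type condition. We give a short, self-contained proof of their theorem. The proof does not use the condition, so it establishes the conjecture for all such sets: if $X$ embeds affinely in $Y$, then every contraction ratio of $X$ is a product of non-negative rational powers of the contraction ratios of $Y$. The argument consists of the pigeonhole principle and a double count. It requires no projection theorem, ergodic theory, entropy or dimension theory.
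\end{abstract}

\section{Introduction}\label{sec:intro}

Consider two self-similar sets in the line,
\[
X=\bigcup_{i\in I}\varphi_i(X),\qquad Y=\bigcup_{j\in J}\psi_j(Y).
\]
Here $\{\varphi_i\}$ and $\{\psi_j\}$ are finite families of invertible affine contractions, with contraction ratios $\alpha_i,\beta_j\in(0,1)$, and $X,Y$ are compact and have more than one point. Such a set is \emph{strongly separated} if the union is disjoint, and \emph{homogeneous} if its contraction ratios are all equal. Write $\mathcal{E}$ for the set of invertible affine maps $f:\mathbb{R}\to\mathbb{R}$ with $f(X)\subseteq Y$. Feng, Huang and Rao \cite{FHR} predicted that an embedding forces an arithmetic relation between the ratios. We state their conjecture in the form studied in \cite{AHW}.

\begin{conjecture}\label{conj:main}
Let $X,Y$ be strongly separated. If $\mathcal{E}\neq\emptyset$, then $\log\alpha_i\in\spn_{\mathbb{Q}}\{\log\beta_j\}_{j\in J}$ for every $i\in I$.
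\end{conjecture}

For homogeneous $Y$, partial results were obtained in \cite{FHR,Algom}, and the full statement follows from the solution of Furstenberg's intersection conjecture by Shmerkin \cite{Shmerkin} and Wu \cite{Wu}; see also \cite{Austin}. For non-homogeneous $Y$, Feng and Xiong \cite{FX} settled the case where $\dim Y$ is small.

Algom, Hochman and Wu \cite{AHW} replaced the restriction on the dimension by one on the ratios. Suppose that $X$ is homogeneous with ratio $\alpha$, and put $\Lambda=\{\log\beta_j/\log\alpha\}_{j\in J}$. A \emph{$\Lambda$-multi-rotation} is a sequence $(\theta_n)$ in $\mathbb{R}/\mathbb{Z}$ whose increments lie in $\Lambda$ modulo one. The set $\Lambda$ satisfies \emph{Condition} (\uR) if $\{\theta_n : n\in U\}$ has positive upper box dimension for every such sequence and every $U\subseteq\mathbb{N}$ of positive lower density. Their main theorem is the following.

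\begin{thm}[{\cite[Theorem 1.5]{AHW}}]\label{thm:AHW}
Conjecture \ref{conj:main} is true whenever $X$ is homogeneous and $\Lambda$ satisfies Condition \textup{(\uR)}.
\end{thm}

From it they deduce the conjecture for algebraic ratios and for almost all ratios. Their proof combines renormalization in $\mathcal{E}$ with CP-distributions and Orponen's projection theorem for Assouad dimension \cite{Orponen}. Shmerkin and Usuki \cite{SU} recently reached these applications by another route, proving sharp bounds on intersections by $L^q$ methods, again under a Diophantine hypothesis. Condition (\uR) does not follow from rational independence, as Hochman showed in \cite{Hochman}.

We give an elementary proof of Theorem \ref{thm:AHW} in which Condition (\uR) plays no part.

\begin{thm}\label{thm:general}
Suppose that $Y$ is strongly separated and $\mathcal{E}\neq\emptyset$. Then each $\log\alpha_i$ is a linear combination of the $\log\beta_j$ with non-negative rational coefficients. In particular, Conjecture \ref{conj:main} is true.
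\end{thm}

No separation is required of $X$, and the maps may reverse orientation. Non-negativity of the coefficients is part of the original conjecture in \cite{FHR}. That conjecture is posed for totally disconnected self-similar sets in $\mathbb{R}^d$, a generality we do not address. Nor do we obtain the intersection bounds of \cite{Shmerkin,Wu,SU}.

Both theorems reduce in a standard way to the case of a central Cantor set. For $0<\alpha<1/2$, let $C_\alpha\subseteq[0,1]$ be the attractor of $x\mapsto\alpha x$ and $x\mapsto\alpha x+1-\alpha$.

\begin{thm}\label{thm:central}
If $Y$ is strongly separated and $C_\alpha\subseteq Y$, then $\alpha^k=\beta_{j_1}\cdots\beta_{j_s}$ for some $k,s\geq1$ and $j_1,\ldots,j_s\in J$.
\end{thm}

Here is the idea of the proof. Each cylinder of $C_\alpha$ lies in a cylinder of $Y$ of comparable size. There are $2^n$ cylinders of generation $n$, but the corresponding cylinders of $Y$ have only polynomially many scaling constants, so many of them are translates of each other. Translating one onto another places a second copy of a cylinder of $C_\alpha$ in $Y$, at some displacement $t$ from the first. Doing this in $K$ disjoint blocks of digits places a translate of the Hilbert cube $\{0,t_1\}+\cdots+\{0,t_K\}$ in $Y$. For large $K$, the gaps of $Y$ prevent the $t_i$ from all having the same order of magnitude. So each scale is produced by boundedly many disjoint blocks. On the other hand, if the conclusion of Theorem \ref{thm:central} fails, a block of length $n$ produces on average at least a constant times $n$ scales. Using many different block lengths, we find a scale that is produced too often.

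Several of the ingredients come from earlier work. Rescaling an embedding by cylinder maps goes back to \cite{FHR,FX}, and rescaling a whole family of embeddings with a common scaling constant is central to \cite{AHW}. Grouping words by their letter counts is a familiar device; see e.g.\ \cite{GSSY}. Most importantly, the scheme of the count in Section \ref{sec:proof} is adapted from OpenAI's proof of the exact overlaps conjecture \cite{OpenAI} (a conjecture also proved by Kittle and Kogler \cite{KK}). There too, a block yields pairs at linearly many scales of uncontrolled depth, block lengths are chosen successively so that the blocks relevant to one scale are disjoint, and one averages over scales. What we add is the Hilbert cube obstruction (Proposition \ref{prop:upper}), which takes the place of entropy estimates, and the observation that the mere absence of a multiplicative relation gives all the separation that is needed (Lemma \ref{lem:separation}). No result from any of these papers is used in the proof.

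Section \ref{sec:prelim} fixes notation and proves two lemmas on finite sets. Section \ref{sec:renorm} bounds how often a scale can be produced. Section \ref{sec:proof} gives the opposite bound and proves Theorem \ref{thm:central}. Theorems \ref{thm:general} and \ref{thm:AHW} are deduced in Section \ref{sec:remaining}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Self-similar sets, and standing assumptions}\label{sec:standing}

Until the end of Section \ref{sec:proof} we are in the setting of Theorem \ref{thm:central}. Thus $Y$ is strongly separated, $0<\alpha<1/2$, and
\[
X=C_\alpha\subseteq Y,\qquad I=\{0,1\},\qquad \varphi_i(x)=\alpha x+i(1-\alpha).
\]
For finite words $\uu\in I^*$ and $\jj\in J^*$, possibly empty, write the corresponding compositions as
\[
\varphi_\uu(x)=\alpha^{|\uu|}x+\sigma_\uu,\qquad \psi_\jj(x)=b_\jj x+\tau_\jj,
\]
with the convention $\varphi_{\uu\vv}=\varphi_\uu\circ\varphi_\vv$, and put $\beta_\jj=|b_\jj|$. Since $\alpha<1/2$, the numbers $\sigma_\uu$, $\uu\in I^n$, are distinct. The prefix of length $m$ of $\omega\in I^{\mathbb{N}}$ is denoted by $\omega|_m$. Constants in $O(\cdot)$ depend only on $\alpha$ and the maps $\psi_j$.

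Let $\gamma>0$ be the least distance between two of the sets $\psi_j(Y)$. If $Z\subseteq Y$ has at least two points, then by strong separation the words $\jj$ with $Z\subseteq\psi_\jj(Y)$ are the prefixes of a single finite word, which we call the \emph{address} of $Z$. If $\jj$ is the address of $Z$, then $Z$ meets at least two of the sets $\psi_{\jj j}(Y)$, $j\in J$, and these are at least $\gamma\beta_\jj$ apart. Hence
\begin{equation}\label{eq:address}
\gamma\beta_\jj\leq\diam Z\leq\beta_\jj\diam Y.
\end{equation}

\subsection{Levels}

The \emph{level} of a real number $t\neq0$ is the integer $\ell$ with $\alpha^{\ell+1}<|t|\leq\alpha^\ell$. Fix integers
\[
K\geq\frac{\diam Y}{\alpha\gamma},\qquad M\geq\frac{2}{\alpha}.
\]

\begin{lem}\label{lem:cube}
If $t_1,\ldots,t_K$ are non-zero and have the same level, then $Y$ contains no translate of $\{0,t_1\}+\cdots+\{0,t_K\}$.
\end{lem}

\begin{proof}
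Suppose that it does, and let $\ell$ be the common level. Since $\{0,t\}$ is a translate of $\{0,|t|\}$, there are $y_0,\ldots,y_K\in Y$ with $y_i-y_{i-1}=|t_i|$. Let $\jj$ be the address of $\{y_0,\ldots,y_K\}$. Some two consecutive points lie in different sets $\psi_{\jj j}(Y)$, so $\gamma\beta_\jj\leq\alpha^\ell$. Then
\[
K\alpha^{\ell+1}<y_K-y_0\leq\beta_\jj\diam Y\leq\alpha^\ell\diam Y/\gamma,
\]
contrary to the choice of $K$.
\end{proof}

The next lemma is a metric version of the fact that a tree with few branchings along each path has few leaves.

\begin{lem}\label{lem:levels}
Let $P\subseteq\mathbb{R}$ be finite and $k\geq0$. Suppose that for each $x\in P$ the numbers $y-x$, $y\in P\setminus\{x\}$, have at most $k$ different levels. Then $|P|\leq M^k$.
\end{lem}

\begin{proof}
We may take $k$ to be an integer and use induction. If $|P|\leq1$, as is the case when $k=0$, there is nothing to prove. Otherwise let $d=\diam P$, and split $P$ into at most $M$ parts of diameter at most $\alpha d/2$. Each $x\in P$ is at distance at least $d/2$ from some point of $P$. The level of this distance is smaller than the level of any non-zero difference within a part. So each part satisfies the hypothesis with $k-1$ in place of $k$, and has at most $M^{k-1}$ points.
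\end{proof}

\section{Renormalization and Hilbert cubes}\label{sec:renorm}

\subsection{The renormalized embeddings}

Let $W=[-1,2]$, and note that $\varphi_i(W)\subseteq W$. For $\uu\in I^n$, let $\jj(\uu)$ be the address of $Y\cap\varphi_\uu(W)$. This set contains $\varphi_\uu(X)$, so its diameter is between $\alpha^n$ and $3\alpha^n$. Define
\[
r(\uu)=\frac{b_{\jj(\uu)}}{\alpha^n},\qquad p(\uu)=\sigma_\uu-\tau_{\jj(\uu)}.
\]
These numbers describe the embedding $\psi_{\jj(\uu)}^{-1}\circ\varphi_\uu\in\mathcal{E}$, which is the map $x\mapsto(x+\alpha^{-n}p(\uu))/r(\uu)$. With $\rho=\max\{\diam Y,3/\gamma\}\geq1$, we have
\begin{equation}\label{eq:bounds}
\rho^{-1}\leq|r(\uu)|\leq\rho,\qquad |p(\uu)|\leq\rho^2\alpha^n.
\end{equation}
The bounds on $r$ follow from \eqref{eq:address}. The bound on $p$ holds because $0\in X\subseteq Y$, so that both $\sigma_\uu$ and $\tau_{\jj(\uu)}$ belong to $\psi_{\jj(\uu)}(Y)$.

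Now let $\ww\in I^m$ and $\uu\in I^n$, $n\geq1$. Since $\varphi_{\ww\uu}(W)\subseteq\varphi_\ww(W)$, we have $\jj(\ww\uu)=\jj(\ww)\kk$ for some word $\kk$. By \eqref{eq:bounds}, $\kk$ belongs to
\[
J_n=\{\kk\in J^* : \beta_\kk\geq\rho^{-2}\alpha^n\}.
\]
Composing the maps gives
\begin{equation}\label{eq:cocycle}
r(\ww\uu)=r(\ww)\,\frac{b_\kk}{\alpha^n},\qquad
p(\ww\uu)=p(\ww)+\alpha^m\bigl(\sigma_\uu-r(\ww)\tau_\kk\bigr).
\end{equation}
The words in $J_n$ have length $O(n)$, so $J_n$ is finite.

\subsection{Twins}

\begin{defn}
Two words $\uu,\vv\in I^*$ are \emph{twins} if they have the same length and $r(\uu)=r(\vv)$.
\end{defn}

This is an equivalence relation. The number $b_\kk$ depends only on how often each letter occurs in $\kk$, so it takes $O(n^{|J|})$ values on $J_n$. By \eqref{eq:cocycle}, for every $\ww\in I^*$,
\begin{equation}\label{eq:classes}
\text{the $2^n$ words $\ww\uu$, $\uu\in I^n$, fall into $O(n^{|J|})$ classes of twins.}
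\end{equation}

\begin{lem}\label{lem:transfer}
Let $\uu,\vv\in I^n$ be twins and let $|s|\leq\alpha^n$. If $\varphi_\vv(X)+s\subseteq Y$, then
\[
\varphi_\uu(X)+s+p(\vv)-p(\uu)\subseteq Y.
\]
\end{lem}

\begin{proof}
Since $|s|\leq\alpha^n$, we have $\varphi_\vv(X)+s\subseteq Y\cap\varphi_\vv(W)\subseteq\psi_{\jj(\vv)}(Y)$. Subtracting $\tau_{\jj(\vv)}$ gives
\[
\alpha^nX+s+p(\vv)\subseteq b_{\jj(\vv)}Y=b_{\jj(\uu)}Y.
\]
Now add $\tau_{\jj(\uu)}=\sigma_\uu-p(\uu)$. The left side becomes the set in the statement, and the right side becomes $\psi_{\jj(\uu)}(Y)\subseteq Y$.
\end{proof}

\subsection{Each level is produced by few blocks}

For $\ww\in I^m$ and $\uu\in I^n$, let $S(\ww,\uu)$ be the set of levels of the non-zero numbers
\[
p(\ww\vv)-p(\ww\uu),\qquad\text{where $\vv\in I^n$ and $\ww\vv$ is a twin of $\ww\uu$.}
\]

\begin{defn}
A \emph{block} is an interval of integers $(m,m+n]$ with $m\geq0$ and $n\geq1$. It \emph{produces} the level $\ell$ along $\omega\in I^{\mathbb{N}}$ if $\ell\in S(\ww,\uu)$, where $\ww=\omega|_m$ and $\ww\uu=\omega|_{m+n}$.
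\end{defn}

\begin{prop}\label{prop:upper}
For any $\omega$ and $\ell$, there do not exist $K$ pairwise disjoint blocks in $(0,\ell-K]$ that all produce $\ell$ along $\omega$.
\end{prop}

\begin{proof}
Suppose that $(m_1,m_1'],\ldots,(m_K,m_K']$ are such blocks, listed from left to right. Put $\uu_i=\omega|_{m_i'}$, and let $\uu_0$ be the empty word. For $1\leq i\leq K$ there is a twin $\vv_i$ of $\uu_i$ that begins with $\omega|_{m_i}$ and for which $t_i=p(\vv_i)-p(\uu_i)$ has level $\ell$. Set $F_0=\{0\}$ and $F_i=F_{i-1}+\{0,t_i\}$. We claim that
\[
\varphi_{\uu_i}(X)+F_i\subseteq Y\qquad(0\leq i\leq K).
\]
For $i=0$ this says $X\subseteq Y$. Assume it for $i-1$, and let $s\in F_{i-1}$. Both $\uu_i$ and $\vv_i$ begin with $\uu_{i-1}$, so both $\varphi_{\uu_i}(X)+s$ and $\varphi_{\vv_i}(X)+s$ lie in $Y$. Also, since $K\leq2^K\leq\alpha^{-K}$,
\[
|s|\leq K\alpha^\ell\leq\alpha^{\ell-K}\leq\alpha^{m_i'}.
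\]
By Lemma \ref{lem:transfer}, $\varphi_{\uu_i}(X)+s+t_i$ lies in $Y$ as well. This proves the claim, and the case $i=K$ contradicts Lemma \ref{lem:cube}.
\end{proof}

\section{Proof of Theorem \ref{thm:central}}\label{sec:proof}

Throughout this section we assume, aiming at a contradiction, that
\begin{equation}\label{eq:H}
\alpha^k\neq\beta_\kk\qquad\text{for all $k\geq1$ and $\kk\in J^*$.}
\end{equation}

\subsection{Separation}

Call a word $\ww\in I^m$ \emph{$(n,L)$-separated} if
\[
|p(\ww\vv)-p(\ww\uu)|\geq\alpha^{m+L}\qquad\text{for all distinct $\uu,\vv\in I^n$.}
\]
The next lemma is the only place where \eqref{eq:H} is used. We shall need no bound on $L$ in terms of $n$, and this is why no Diophantine condition appears.

\begin{lem}\label{lem:separation}
For every $n\geq1$ there is a $Q\geq1$ such that the following holds for all sufficiently large $L$ and all $\omega\in I^{\mathbb{N}}$. Among any $2Q$ consecutive terms of the sequence $\omega|_0,\omega|_n,\omega|_{2n},\ldots$, at least $Q$ are $(n,L)$-separated.
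\end{lem}

\begin{proof}
Let $Q$ be the cardinality of the finite set
\[
\Delta=\{(\sigma_\vv-\sigma_\uu,\ \tau_{\kk'}-\tau_\kk) : \uu,\vv\in I^n,\ \uu\neq\vv,\ \kk,\kk'\in J_n\}.
\]
Say that $(\xi,\eta)\in\Delta$ \emph{spoils} $\ww$ if $|\xi-r(\ww)\eta|<\alpha^L$. By \eqref{eq:cocycle}, a word that no pair spoils is $(n,L)$-separated. So it suffices to show that each pair spoils at most one of $2Q$ consecutive terms.

Let $\ww,\ww'$ be two of these terms, with $\ww$ the shorter. By \eqref{eq:cocycle}, $r(\ww')=\kappa\, r(\ww)$ for some $\kappa$ in the finite set
\[
\{b_\kk/\alpha^k : 1\leq k\leq2Qn,\ \kk\in J_k\}.
\]
If $(\xi,\eta)$ spoils both words, then
\[
|(1-\kappa)\xi|=\bigl|(\xi-r(\ww')\eta)-\kappa(\xi-r(\ww)\eta)\bigr|<(1+|\kappa|)\alpha^L.
\]
But $\xi\neq0$, and $\kappa\neq1$ by \eqref{eq:H}. Since $\xi$ and $\kappa$ range over finite sets that depend only on $n$, the inequality is impossible once $L$ is large in terms of $n$.
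\end{proof}

\subsection{A long block produces many levels}

Fix $c>0$ with $M^{2c}<2$.

\begin{lem}\label{lem:many}
Let $D\geq1$, and let $n$ be sufficiently large in terms of $D$. If $\ww\in I^m$ is $(n,L)$-separated for some $L$, then for at least half of the words $\uu\in I^n$,
\[
\bigl|S(\ww,\uu)\cap[m+n+D,\ m+L]\bigr|\geq cn.
\]
\end{lem}

\begin{proof}
Call $\ww\uu$ \emph{poor} if $|S(\ww,\uu)|\leq2cn$. Since $\ww$ is separated, $p$ is injective on the words $\ww\uu$. Apply Lemma \ref{lem:levels} to the values of $p$ on the poor words in one class of twins. It shows that the class contains at most $M^{2cn}$ poor words. By \eqref{eq:classes}, the total number of poor words is $O(n^{|J|}M^{2cn})$, which is at most $2^{n-1}$ for large $n$.

If $\ww\uu$ is not poor, then $S(\ww,\uu)$ has more than $2cn$ elements. They are at most $m+L$ by separation, and at least $m+n-O(1)$ by \eqref{eq:bounds}. So at most $D+O(1)$ of them are smaller than $m+n+D$, and $D+O(1)\leq cn$ for large $n$.
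\end{proof}

From now on the digits of $\omega$ are chosen independently and uniformly at random. For positive integers $n,D,L,N$, let $A_N(n,D,L)$ be the number of pairs $(B,\ell)$ such that $1\leq\ell\leq N$ and
\begin{enumerate}
\item $B=(m,m+n]$ is a block with $m$ divisible by $n$;
\item $B\subseteq(\ell-L,\ \ell-D]$;
\item $B$ produces $\ell$ along $\omega$.
\end{enumerate}
This number depends only on $\omega|_N$, so its expectation is a finite average.

\begin{prop}\label{prop:lower}
For every $D\geq1$ there are $n\geq1$ and $L>D$ such that
\[
\liminf_{N\to\infty}\frac1N\,\mathbb{E}A_N(n,D,L)\geq\frac c4.
\]
\end{prop}

\begin{proof}
Choose $n$ by Lemma \ref{lem:many}, and then $L>D$ by Lemma \ref{lem:separation}. Condition 2 says exactly that $m+n+D\leq\ell\leq m+L$. Let $m\in[0,N-L]$ be a multiple of $n$. By Lemma \ref{lem:many}, conditionally on any $(n,L)$-separated value of $\omega|_m$, the block $(m,m+n]$ contributes at least $cn$ pairs with probability at least $1/2$. By Lemma \ref{lem:separation}, the number of such $m$ for which $\omega|_m$ is $(n,L)$-separated is at least $N/(2n)-o(N)$, uniformly in $\omega$. Summing over $m$,
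\[
\mathbb{E}A_N(n,D,L)\geq\frac{cn}{2}\Bigl(\frac{N}{2n}-o(N)\Bigr)=\frac{cN}{4}-o(N).\qedhere
\]
\end{proof}

\subsection{The double count}

Fix an integer $R>4K/c$ and set $D_1=K$. For $i=1,\ldots,R$ in turn, apply Proposition \ref{prop:lower} with $D=D_i$, and call the resulting numbers $n_i$ and $D_{i+1}>D_i$. Since $Rc/4>K$, for large $N$ there is an $\omega$ with
\[
\sum_{i=1}^{R}A_N(n_i,D_i,D_{i+1})>KN.
\]
Hence some level $\ell\in\{1,\ldots,N\}$ occurs in more than $K$ of the pairs $(B,\ell)$ counted by this sum.

Consider the blocks in those pairs. The ones counted by the $i$-th term are pairwise disjoint by condition 1, and they lie in $(\ell-D_{i+1},\ \ell-D_i]$ by condition 2. These $R$ intervals are themselves pairwise disjoint, and none extends beyond $\ell-K$. So we have more than $K$ pairwise disjoint blocks in $(0,\ell-K]$, each producing $\ell$ along $\omega$. This contradicts Proposition \ref{prop:upper}. Therefore \eqref{eq:H} is false, and Theorem \ref{thm:central} is proved. \qed

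\section{Proof of Theorems \ref{thm:general} and \ref{thm:AHW}}\label{sec:remaining}

We drop the assumptions of Section \ref{sec:standing} and return to the notation of the introduction.

\subsection{Proof of Theorem \ref{thm:general}}

We pass to homogeneous subsets of $X$ in the usual way; compare \cite[Section 6]{AHW}. Let $V=\spn_{\mathbb{Q}}\{\log\beta_j\}$, and let $\Gamma\subseteq V$ be the cone of combinations of the $\log\beta_j$ with non-negative rational coefficients.

Since $X$ is not a point, two of its defining maps, say $g$ and $h$, have different fixed points. Then $gh\neq hg$, although these two compositions have the same slope. Let $\lambda$ be the absolute value of that slope. Fix $i\in I$. For every large $N$, the maps
\[
\varphi_i^{2N}\,gh\,gh\qquad\text{and}\qquad\varphi_i^{2N}\,gh\,hg
\]
are distinct and have the same positive slope $\alpha=(\alpha_i^N\lambda)^2<1/2$. Their attractor is contained in $X$, and the affine map sending their fixed points to $0$ and $1$ carries it onto $C_\alpha$. As $\mathcal{E}\neq\emptyset$, there is an invertible affine map $f$ with $C_\alpha\subseteq f(Y)$. The set $f(Y)$ is self-similar and strongly separated for the maps $f\psi_jf^{-1}$, whose ratios are the $\beta_j$. Theorem \ref{thm:central} therefore gives
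\begin{equation}\label{eq:cone}
N\log\alpha_i+\log\lambda\in\Gamma\qquad\text{for all large $N$.}
\end{equation}
Subtracting two consecutive instances shows that $\log\alpha_i\in V$. This proves Conjecture \ref{conj:main}.

For non-negativity we use Farkas' lemma over $\mathbb{Q}$ (see \cite[Chapter 7]{Schrijver}): if a vector in a finite-dimensional rational vector space lies outside a finitely generated convex cone, then some linear functional is non-negative on the cone and negative at the vector. By \eqref{eq:cone}, $\log\lambda\in V$. If $\log\alpha_i\notin\Gamma$, such a functional $V\to\mathbb{Q}$ would be negative at $N\log\alpha_i+\log\lambda$ for large $N$, contradicting \eqref{eq:cone}. \qed

\subsection{Proof of Theorem \ref{thm:AHW}}

Theorem \ref{thm:AHW} is a special case of Conjecture \ref{conj:main}, which has just been proved. We also recover the formally stronger statement that Condition (\uR) by itself forces $\mathcal{E}=\emptyset$. Indeed, if $X$ is homogeneous with ratio $\alpha$ and $\mathcal{E}\neq\emptyset$, then clearing denominators in Theorem \ref{thm:general} gives $\alpha^k=\beta_{j_1}\cdots\beta_{j_s}$ with $k,s\geq1$. The increments
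\[
\frac{\log\beta_{j_1}}{\log\alpha},\ \ldots,\ \frac{\log\beta_{j_s}}{\log\alpha}
\]
sum to the integer $k$. Repeating them periodically gives a $\Lambda$-multi-rotation that takes finitely many values, so Condition (\uR) fails with $U=\mathbb{N}$. \qed

\end{document}
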